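\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\bA}{\mathbb A}\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}\newcommand{\cU}{\mathcal U}\newcommand{\cE}{\mathcal E}
\newcommand{\sT}{\mathsf T}\newcommand{\Nm}{\mathbf N}\newcommand{\fX}{\mathfrak X}
\newcommand{\m}{\mathfrak m}\newcommand{\f}{\mathbf f}\newcommand{\g}{\mathbf g}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Fr}{\mathrm{Fr}}
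\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Fitt}{\mathrm{Fitt}}\newcommand{\diag}{\mathrm{diag}}
\newcommand{\La}{L^{\mathrm{alg}}}\newcommand{\rb}{\overline\rho}\newcommand{\BF}{\mathrm{BF}}

\begin{document}
\title{The Iwasawa main conjecture for $\GL_2\times\GL_2$ on the near-central branch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be newforms of distinct even weights and coprime square-free levels greater than $1$, so that neither has CM. Under explicit hypotheses on $p$, we prove the Iwasawa main conjecture for $f\times g$, integrally and in one and three variables, on the branch through the near-central point. We also prove the $p$-part of the Bloch--Kato formula at that point. The lower bound for the Selmer group comes from a theta lift to a compact form of $\mathrm{GSp}_4$. The key step shows that this lift is non-zero modulo $p$, by means of four toric periods for $\GL_2\times\mathrm{Res}_{K/\QQ}\GL_1$.
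\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $f\in S_{k_f}(\Gamma_0(N_f))$ and $g\in S_{k_g}(\Gamma_0(N_g))$ be newforms of even weights $k_f>k_g\ge2$. We assume that $N_f$ and $N_g$ are square-free, coprime and greater than $1$, and we put $N=N_fN_g$. We fix a prime $p\nmid N$ with $p>\max\{7,k_f+1\}$.

The main conjecture for the convolution $f\times g$ predicts that Hida's $p$-adic $L$-function generates the characteristic ideal of a Selmer group. Beilinson--Flach elements bound this Selmer group from above. The aim of this article is to bound it from below, and thereby to prove the predicted equality for convolutions with no CM factor.

The closest earlier results are the following.
\begin{itemize}
\item Kings--Loeffler--Zerbes \cite{KLZ}, building on \cite{LLZ}, proved the upper bound under a big image hypothesis. B\"uy\"ukboduk--Lei \cite{BL} proved it, up to error terms, when one factor is a CM family, which may be residually reducible. They expect equality to follow from Eisenstein congruences.
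\item Eisenstein congruences on unitary groups give lower bounds when one factor is a CM form or an Eisenstein series; see \cite{SU,Wan,CLW,BCS}. The method uses that this factor comes from a character.
\item For two non-CM forms, B\"ocherer--Dummigan--Schulze-Pillot \cite{BDSP} and Agarwal--Klosin \cite{AK} obtained Selmer classes from congruences for Yoshida lifts, assuming that certain auxiliary quantities are $p$-adic units. Hsieh--Namikawa \cite{HN} proved that Yoshida lifts are non-zero modulo $p$. Hsieh--Palvannan \cite{HP} bounded the Selmer group from below by the congruence ideal of a family of Yoshida lifts.
\item For our pair $(f,g)$ the upper bound of \cite{KLZ} does not apply. The group $G_{\QQ(\mu_{p^\infty})}$ acts through $\mathrm{SO}_4$, where no element has a one-dimensional space of coinvariants. Xu \cite{Xu}, developing an argument of OpenAI and of Fan--Wan, dispenses with such an element for the $\mu$-invariant, but still uses it at the other height-one primes.
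\end{itemize}

We replace the Yoshida lift by the lift of Ibukiyama--Ihara \cite{II} to a definite quaternionic unitary group. There the Petersson pairing is perfect and the inner product of the lift unfolds to a Rankin--Selberg integral. The difficulty is then to show that the lift is non-zero modulo $p$. We test it against two CM forms. This produces two triple product periods, one on $\GL_2$ and one on a definite quaternion algebra, and we show that they can be made units simultaneously. The use of theta lifts to produce congruences goes back to \cite{HLS}, and the idea of testing against two CM forms is taken from \cite{Wan}.

\subsection{Setup}
Fix an isomorphism $\CC\cong\CC_p$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\QQ_p$, with uniformizer $\varpi$. Put
\[m=(k_f-k_g)/2,\qquad s_0=(k_f+k_g)/2-1.\]
The functional equation of $L(f\times g,s)$ exchanges the two near-central points $s_0$ and $s_0+1$.

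\begin{defn}[Galois representations]
For $h\in\{f,g\}$, let $\rho_h:G_\QQ\to\GL_2(\cO)$ be the representation with trace $a_v(h)$ on the arithmetic Frobenius $\Fr_v$. The representation
\[T:=\Hom(\rho_g(m),\rho_f)\cong\rho_f\otimes\rho_g(-s_0)\]
is self-dual. We write $\fX$ for the Pontryagin dual of the Bloch--Kato Selmer group $H^1_{\rm f}(\QQ,T\otimes\QQ_p/\ZZ_p)$.
\end{defn}

\begin{defn}[The algebraic $L$-value]
The congruence number $\eta_f$ is defined by requiring that $h\mapsto\langle h,f\rangle/\langle f,f\rangle$ map $S_{k_f}(\Gamma_0(N_f),\cO)$ onto $\eta_f^{-1}\cO$. We put
\[\La:=\eta_f\,\frac{L(f\times g,s_0+1)}{\pi^{k_f+1}\langle f,f\rangle}.\]
This number is algebraic, and it is non-zero because $s_0+1$ lies on the edge of the critical strip.
\end{defn}

\begin{defn}[Families]
Suppose that $f$ and $g$ are $p$-ordinary. Let $\f$ and $\g$ be the branches of the Hida families through them, with coefficient rings $\Lambda_\f$ and $\Lambda_\g$. Let $H_\f$ generate the congruence ideal of $\f$; it specializes at $f$ to $\eta_f$, up to a unit. Let $\Lambda$ be the Iwasawa algebra over $\cO$ of the cyclotomic $\ZZ_p$-extension, with $G_\QQ$ acting by the inverse of the tautological character. Put
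\[R=\Lambda_\f\widehat\otimes\Lambda_\g\widehat\otimes\Lambda,\qquad \TT=\rho_\f\widehat\otimes\rho_\g(1-s_0)\widehat\otimes\Lambda,\qquad \TT^{\rm cyc}=T(1)\otimes\Lambda.\]
We write $\widetilde H^2_{\rm f}$ for the second cohomology of Nekov\'a\v r's Selmer complex \cite{Nek}, with the Greenberg condition $F^+\TT$ at $p$ given by the ordinary line $F^+\rho_\f$. Let $L_p(\f,\g)\in H_\f^{-1}R$ be Hida's three-variable $p$-adic $L$-function \cite[\S7.7]{KLZ} on the component of the cyclotomic variable that contains $s_0$. Let $L_p(f,g)$ be its specialization at $(f,g)$.
\end{defn}

\subsection{Main results}
The following two hypotheses are in force throughout.
\begin{enumerate}
\item[{\bf(Irr)}] The residual representations $\rb_f$ and $\rb_g$ are absolutely irreducible, of conductors $N_f$ and $N_g$.
\item[{\bf(Gen)}] Every prime $v\mid N$ satisfies $v^4\not\equiv1\bmod p$. If $h\in\{f,g\}$ is the form of level prime to $v$, the ratio of the eigenvalues of $\rb_h(\Fr_v)$ does not lie in $\{1,v^{\pm1},v^{\pm3}\}$.
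\end{enumerate}
Our lower bound requires no ordinarity.

\begin{theorem}[Theorem~\ref{thm:lower}]\label{intro:A}
We have $\Fitt_\cO(\fX)\subset\La\cO$.
\end{theorem}

For the equalities we add one more hypothesis.
\begin{enumerate}
\item[{\bf(Ord)}] The forms $f$ and $g$ are $p$-ordinary. If $k_f=k_g+2$, then $a_p(f)\not\equiv a_p(g)\bmod\varpi$.
\end{enumerate}

\begin{theorem}[Theorem~\ref{thm:IMC}]\label{intro:B}
Assume {\bf(Ord)}.
\begin{enumerate}
\item[i)] The module $\fX$ is finite and $\Fitt_\cO(\fX)=\La\cO$.
\item[ii)] The $\Lambda$-module $\widetilde H^2_{\rm f}(\QQ,\TT^{\rm cyc})$ is torsion, with characteristic ideal $\eta_fL_p(f,g)\Lambda$.
\item[iii)] We have $\Fitt_R\,\widetilde H^2_{\rm f}(\QQ,\TT)=H_\f L_p(\f,\g)R$.
\end{enumerate}
\end{theorem}

Part (i) is the $p$-part of the Bloch--Kato conjecture, written with Hida's canonical period. No power of $p$ is lost in (ii) or (iii), the ring $R$ need not be regular, and $p$ may be a congruence prime for $f$ or $g$.

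\begin{remark}
The theta lift sees only the near-central value. We therefore prove the main conjecture on the branch through $s_0$ and make no claim about the other branches. Since $g$ has no CM, we also do not settle the equalities conjectured in \cite{BL} for arbitrary ray class characters.
\end{remark}

\subsection{Overview}
\begin{itemize}
\item In \S\ref{sec:aux} we choose an auxiliary imaginary quadratic field $K$. The theta lift is introduced in \S\ref{sec:theta}.
\item In \S\ref{sec:nv} we prove that the lift is non-zero modulo $p$.
\item In \S\ref{sec:res} we compute its inner product, prove the main results and give an example with $p=137$.
\item Appendix~\ref{app} contains the Euler system argument.
\end{itemize}

\section{Residual representations and auxiliary primes}\label{sec:aux}
A \emph{congruent pair} is a pair of newforms $(f',g')$ with trivial characters and with the same weights, levels and residual representations as $(f,g)$.

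\begin{lemma}\label{lem:res}
\begin{enumerate}
\item[i)] In suitable bases, the image under $\rb_f\times\rb_g$ of the absolute Galois group of any solvable extension of $\QQ$ contains $\SL_2(\FF_p)\times\SL_2(\FF_p)$. The representation $\overline T$ is absolutely irreducible and $\overline T\not\cong\overline T(1)$.
\item[ii)] For $v\mid N$ and all $i$, we have $H^i(\QQ_v,\overline T)=H^i(\QQ_v,\overline T(1))=0$.
\item[iii)] Let $\rho_1$ and $\rho_2$ be lifts of $\rb_f$ and $\rb_g(m)$ to $\overline\ZZ_p$ that are unramified outside $Np$ and crystalline with Hodge--Tate weights in $[0,k_f-1]$. Then $(\rho_1,\rho_2)=(\rho_{f'},\rho_{g'}(m))$ for a congruent pair.
\end{enumerate}
\end{lemma}
\begin{proof}
i) Inertia at a prime dividing $N_f$ acts by non-trivial unipotents on $\rb_f$ and trivially on $\rb_g$. By irreducibility and Dickson's theorem, its conjugates generate a group containing $\SL_2(\FF_p)\times1$. The same holds with $f$ and $g$ exchanged, and $\SL_2(\FF_p)$ is perfect. The determinants of $\overline T$ and $\overline T(1)$ differ because $p>5$.

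ii) The semisimplification of $\overline T|_{G_{\QQ_v}}$ is unramified. The square of each Frobenius eigenvalue is $v^{\pm1}$ times the ratio in {\bf(Gen)} or its inverse. So no eigenvalue is $1$ or $v^{\pm1}$, and $H^0$ and $H^2$ vanish. The Euler characteristic formula gives $H^1=0$.

iii) Fontaine--Laffaille theory determines the Hodge--Tate weights. The determinants are powers of the cyclotomic character, since no $v\mid N$ is $1$ modulo $p$. The lifts are modular by \cite{DFG}. Their conductors equal the residual ones by \cite{Car} and {\bf(Gen)}.
\end{proof}

For $v\nmid Np$, let $\alpha^{\pm1}$ and $\beta^{\pm1}$ be the unitary Satake parameters of $f$ and $g$. We call $v$ \emph{generic} if, modulo $\varpi$,
\[v^4\ne1,\qquad \alpha^2,\beta^2\notin\{1,v^{\pm1}\},\qquad \alpha^2\beta^{\pm2}\notin\{1,v^{\pm2}\}.\]
The trace takes at least $p$ values on a coset of $\SL_2(\FF_p)$. The ratio of the eigenvalues thus takes at least $(p+1)/2\ge6$ values up to inversion. The conditions above exclude two such values of $\alpha^2$, and then at most five of $\beta^2$. By Lemma~\ref{lem:res}(i) and Chebotarev's theorem, every invertible residue class on which $v^4\not\equiv1\bmod p$ contains infinitely many generic primes. As $(p-1)/2>4$, the following choices are possible.

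\begin{defn}
Fix a generic prime $r\equiv3\bmod8$, $r>3$, such that all primes dividing $Np$ are inert in $K:=\QQ(\sqrt{-r})$. Fix an odd generic prime $\ell$ inert in $K$, and primes $q_f\mid N_f$ and $q_g\mid N_g$. Let $S$ be the set of primes dividing $Nr\ell$, and put $S_0=S\setminus\{q_f\}$.
\end{defn}
No prime of $S$ splits in $K$, and the class number of $K$ is odd.

\section{Theta series on quaternionic groups}\label{sec:theta}
\subsection{Integral automorphic forms}
Let $D$ and $D'$ be the definite quaternion algebras of discriminants $q_g$ and $q_f$, with fixed maximal orders containing $\cO_K$. We write $\Nm$ for reduced norms. Let $G$ be the similitude group of the hermitian space $D^2$ with form $Q(\xi)=\Nm\xi_1+\Nm\xi_2$, and let $\mu$ be its multiplier.

Until \S\ref{sub:BK} we replace $\cO$ by a complete discrete valuation ring $\cW\subset\CC_p$ with residue field $\overline\FF_p$, enlarged when necessary. The symbol $\doteq$ denotes equality up to $\cW^\times$. Automorphic forms have maximal level outside $S$ and are normalized unitarily. This does not affect integrality, since square roots of $p$-adic units lie in $\cW^\times$. A vector-valued form on a definite group is \emph{integral} if its values on the prime-to-$p$ finite adeles lie in the standard lattice. A form on $\GL_2$ is integral if its $q$-expansions are. By strong approximation, forms on $D^\times$, $D'^\times$ and $G$ are determined by their restrictions to the $S$-adic points.

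Since $v^4\not\equiv1\bmod p$ for $v\in S$, the compact open subgroups of all our $S$-adic groups have pro-order prime to $p$. We normalize Haar measures so that their volumes are units. Averaging then preserves integrality, and the bilinear Petersson pairing on a definite group is perfect at each level. An integral over an adelic torus is a unit times a finite sum.

Put $\cV_j=\mathrm{Sym}^j\cW^2$, and let $M_f$ be the localization of $S_{k_f}(\Gamma_0(N_f),\cW)$ at $\rb_f$. Let $M_g$ be the localization at $\rb_g$ of the module of integral $\cV_{k_g-2}$-valued forms on $D^\times$ of Eichler level $N_g/q_g$. Define $M_f'$ on $D'^\times$ in the same way. Let $\cH_f$ and $\cH_g$ be the algebras generated by the $T_v$ with $v\notin S\cup\{p\}$. We use the minimal Fontaine--Laffaille case of the Taylor--Wiles--Diamond theorem \cite{Dia}; for definite algebras see \cite[Theorem 3.2]{Tay} and \cite[\S6]{CH}.

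\begin{theorem}
The modules $M_f'$ and $M_g$ are free of rank one over $\cH_f$ and $\cH_g$.
\end{theorem}

These modules are self-dual, so both algebras are Gorenstein. The algebra $\cH_f$ is the full Hecke algebra of $M_f$. Indeed, it contains $T_v$ for all $v\nmid N_fp$ by Chebotarev's theorem, the $U_v$ are scalars, and $q\,d/dq$ is injective on cusp forms of weight $k_f<p$ modulo $\varpi$. Hence $M_f=\Hom(\cH_f,\cW)$.

Let $f^{D'}\in M'_f$ and $g^D\in M_g$ be eigenforms corresponding to $f$ and $g$ that are non-zero modulo $\varpi$. By the above, $\langle f^{D'},f^{D'}\rangle\doteq\eta_f$. Put
\[\lambda_f=\eta_f\langle\cdot,f\rangle/\langle f,f\rangle,\qquad \lambda_g=\langle\cdot,g^D\rangle,\qquad \lambda_{f,g}=\lambda_f\otimes\lambda_g,\qquad M=M_f\otimes M_g.\]
The dual $M^\vee$ is free over $\cH_f\otimes\cH_g$ on $\lambda_0=a_1\otimes\langle\cdot,g_1\rangle$, where $g_1$ generates $M_g$. The socle of $M^\vee/\varpi$ is spanned by $\lambda_{f,g}$. Averaging at $S$ and applying Hecke idempotents, we regard elements of $M^\vee$ as integral functionals on forms of any level at $S$.

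\subsection{The theta kernels}
For $n=1,2$, let $\Phi$ be a $\cW$-valued Schwartz function on $D_S^n\times\QQ_S^\times$, extended outside $S$ by the characteristic function of $\cO_{D,v}^n\times\ZZ_v^\times$. We use the Weil representation for similitudes of \cite[\S2.1]{YZZ}, which preserves such functions. A harmonic polynomial $P$ of degree $d$ on $D^n$ gives a form on $\GL_2$ of weight $2n+d$ with $q$-expansion
\begin{equation}\label{eq:theta}
\sum_{u\in\QQ_{>0}}\sum_{\xi\in D^n}\Phi\bigl(x^{-1}\xi y,\ u\mu(x)/\Nm y\bigr)\,u^{d/2}P(\xi)\,q^{uQ(\xi)} .
\end{equation}
Here $y$ is a finite adelic point of $D^\times$. So is $x$ if $n=1$, with $\mu=Q=\Nm$. If $n=2$, then $x$ is a finite adelic point of $G$.

For $n=1$ the harmonic polynomials of degree $j$ form $\cV_j\boxtimes\cV_j$. We obtain a kernel $\theta_1(x,y,h;\Phi)\in\cV_j\otimes\cV_j$, where $h$ is the variable in $\GL_2$. Let $\theta_1'$ be its analogue for $D'$. By the Eichler--Shimizu correspondence, pairing $\theta_1$ in $x$ with a form in a cuspidal representation $\sigma^D$ gives an element of $\sigma^D\otimes\sigma$, where $\sigma$ is the Jacquet--Langlands transfer. Let $\Phi_0$ be the function attached to the Eichler order. Its first Fourier coefficient is the kernel of the identity, so
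\begin{equation}\label{eq:ES}
\lambda_g\,\theta_1(x,\cdot,h;\Phi_0)\doteq g^D(x)g(h),\qquad \lambda_f\,\theta_1'(x,y,\cdot\,;\Phi_0)\doteq f^{D'}(x)\otimes f^{D'}(y).
\end{equation}

For $n=2$ put $a=s_0-2$ and $b=m-1$, so that $a+b=k_f-4$ and $a-b=k_g-2$. Under right multiplication, the $\cV_{a-b}$-isotypic part of the harmonic polynomials of degree $a+b$ is $W\boxtimes\cV_{a-b}$. Here $W$ is the representation of $\mathrm{Sp}_4$ of highest weight $(a,b)$. Since $p>k_f$, these decompositions hold over $\cW$, and $W$ is self-dual. We obtain a kernel $\theta_2(x,y,h;\Phi)\in W\otimes\cV_{k_g-2}$ of weight $k_f$.

\begin{defn}
For $\lambda\in M^\vee$, the theta lift $\Theta_\Phi(\lambda)$ is the integral $W$-valued form $x\mapsto\lambda\,\theta_2(x,\cdot,\cdot\,;\Phi)$ on $G$. It has trivial central character.
\end{defn}

For $v\notin S\cup\{p\}$, let $T_v^G$ be the Hecke operator on $G$ that acts by $v^{(k_f-1)/2}$ times the trace of the Satake parameter in $\mathrm{Sp}_4(\CC)$.

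\begin{lemma}\label{lem:hecke}
The map $\Theta_\Phi$ intertwines $T_v\otimes1+v^m\otimes T_v$ with $T_v^G$. The elements $T_v\otimes1+v^m\otimes T_v$ generate $\cH_f\otimes\cH_g$.
\end{lemma}
\begin{proof}
The first assertion is due to Ihara (see \cite{II}) and amounts to the following count in \eqref{eq:theta}. Let $\xi\in M_{4\times2}(\ZZ_v)$ satisfy $v\mid Q(\xi)$ and have rank $2$, $1$ or $0$ modulo $v$. Its image lies in $1$, $v+1$ or $(v+1)(v^2+1)$ Lagrangian planes of $\FF_v^4$. The operator $T_v$ on $\GL_2$ counts $\xi$ with weight $1$, $1$ or $1+v^3$. The operator on $D^\times$ counts it with weight $0$, $v$ or $v(v+1)$.

For the second assertion, these elements generate the algebra of traces of $\rho_1\oplus\rho_2(m)$, where $\rho_1$ and $\rho_2$ are the Galois representations over $\cH_f$ and $\cH_g$. Choose $e\in\cW[G_\QQ]$ acting residually as $(1,0)$. The trace of $\sigma e^{p^n}$ converges to $\operatorname{tr}\rho_1(\sigma)$. So the algebra contains the traces of both summands.
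\end{proof}

Let $\cU_j$ be the $\cW$-span of the forms $(\theta_1(1,\cdot,\cdot\,;\Phi),w)$ on $D^\times\times\GL_2$, for all $\Phi$ and $w\in\cV_j$. Define $\cU$ in the same way from $\theta_2$ and $w\in W$. Let $*:\cV_a\otimes\cV_b\to\cV_{a-b}$ be the equivariant projection.

\begin{lemma}\label{lem:prod}
We have $\cU_a*\cU_b\subset\cU$.
\end{lemma}
\begin{proof}
A product of two series \eqref{eq:theta} is a sum over pairs $(u_1,u_2)$, in which $c=u_2/u_1$ runs over finitely many positive $S$-units. By Eichler's norm theorem, $c^{-1}=\Nm\gamma$ with $\gamma\in\cO_D[1/S]^\times$. After the substitution $\xi_2\mapsto\gamma\xi_2$, the terms with given $c$ form the series for $n=2$ attached to $\Phi_1(\xi_1,u)\Phi_2(\gamma\xi_2,cu)$. Its polynomial is a product of harmonic polynomials in $\xi_1$ and in $\xi_2$, hence harmonic. The projection $*$ selects its $\cV_{a-b}$-isotypic part.
\end{proof}

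\begin{lemma}\label{lem:link}
Let $\sigma$ be a cuspidal representation of weight $j+2\le k_f$ with CM by $K$, unramified outside $S$, which transfers to $D^\times$. For all integral $h^D\in\sigma^D$ and $h\in\sigma$, the form $h^D\otimes h$ is congruent modulo $\varpi$ to an element of $\cU_j$.
\end{lemma}
\begin{proof}
Let $X\subset\sigma^D$ and $Y\subset\sigma$ be the lattices of integral forms. For $v\in S$, the representation $\sigma_v$ is supercuspidal, or a principal series whose two characters differ by the quadratic character of $K_v/\QQ_v$. As $v^2\not\equiv1\bmod p$, its reduction is irreducible \cite{Vig}. So $Y/\varpi$ is irreducible under $\GL_2(\QQ_S)$. The image of $\cU_j\cap(X\otimes Y)$ modulo $\varpi$ is stable under this group, and therefore has the form $X'\otimes Y/\varpi$.

Take $\Phi$ to be the characteristic function of a small neighbourhood of $(1,1)$, and pair $\theta_1$ with $h^D$ in $x$. The result lies in $\cU_j\cap(X\otimes Y)$. Unfolding shows that its first Fourier coefficient is $\doteq h^D(y)$. Hence $h^D\bmod\varpi$ lies in $X'$.
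\end{proof}

\subsection{Automorphic representations of $G$}
We use the transfer from $G$ to $\mathrm{GSp}_4$ and the description of the endoscopic spectrum in \cite{RW,CG} (see also \cite{DPRT}), together with the Galois representations of \cite{Wei,Urb}.

\begin{theorem}\label{thm:class}
Let $\Pi$ be an automorphic representation of $G$ with trivial central character, unramified outside $S$, with $\Pi_\infty\cong W\otimes\CC$.
\begin{enumerate}
\item[i)] There is a semisimple four-dimensional representation $\rho_\Pi$ of $G_\QQ$, crystalline at $p$ with Hodge--Tate weights in $[0,k_f-1]$. At each $v\ne p,q_g$ where $\Pi$ is unramified, so is $\rho_\Pi$, and the eigenvalues of $\Fr_v$ are $v^{(k_f-1)/2}$ times those of the Satake parameter.
\item[ii)] If $\rho_\Pi\cong\rho_{f'}\oplus\rho_{g'}(m)$ for newforms $f'$ and $g'$, then $\Pi$ has multiplicity one. Each $\Pi_v$ lies in the $L$-packet of the sum of the local parameters of $f'$ and $g'$.
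\end{enumerate}
\end{theorem}

For a congruent pair, the packets at finite places are singletons, because $f'$ and $g'$ are never both discrete series. Thus there is at most one such $\Pi$, which we denote by $\Pi(f',g')$. Its component at $v\nmid N$ is unramified. At $v\mid N/q_g$ it has type IIa in the notation of \cite{RS}. At $q_g$ it is induced from an unramified character of the minimal parabolic subgroup.

Let $U$ be the level that is paramodular at $v\mid N/q_g$ and is the stabilizer of $\cO_{D,v}^2$ elsewhere. Then $\Pi(f',g')^U$ is a line, by \cite{RS} and the Iwasawa decomposition.

\begin{lemma}\label{lem:irr}
Let $(f',g')$ be a congruent pair and $v\in S$. The reduction of $\Pi(f',g')_v$ modulo $\varpi$ is irreducible.
\end{lemma}
\begin{proof}
The prime $p$ is banal for $G(\QQ_v)$, so every irreducible subquotient of the reduction has Iwahori-fixed vectors \cite[Chapter II]{Vig}. It suffices to show that the Iwahori invariants form a simple Hecke module. For this it is enough that their Jacquet exponents be distinct and be linked by invertible intertwining operators. If $v\ne q_g$, the operator for a simple reflection is invertible unless the corresponding root takes the value $v^{\pm1}$.

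If $v\in\{r,\ell\}$, the roots take the values $\alpha^{\pm2}$, $\beta^{\pm2}$ and $\alpha^{\pm1}\beta^{\pm1}$, and genericity applies. If $v\mid N$, let $\alpha^{\pm1}$ now denote the Satake parameters of the form unramified at $v$. For $v\ne q_g$ the exponents are
\[(\alpha,\beta),\quad(\beta,\alpha),\quad(\beta,\alpha^{-1}),\quad(\alpha^{-1},\beta),\qquad\text{with }\beta^2=v^{-1}.\]
They are linked through the root values $\alpha/\beta$, $\alpha^2$ and $\alpha\beta$. For $v=q_g$ the exponents are $\alpha^{\pm1}$ and the Hecke algebra has parameters $(v^2,v)$. The operator is then invertible unless $\alpha^2\in\{v^{\pm1},v^{\pm3}\}$. In both cases {\bf(Gen)} gives what is needed.
\end{proof}

\section{Non-vanishing modulo $p$}\label{sec:nv}
\subsection{Toric periods}
Let $\sT$ be the torus $K^\times/\QQ^\times$, put $[\sT]=\sT(\QQ)\backslash\sT(\bA_f)$, and let $\sT^c$ be the maximal compact subgroup of $\sT(\bA_f^\ell)$. The next proposition is a form of Vatsal's argument \cite{Vat} that allows arbitrary test vectors.

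\begin{proposition}\label{prop:vatsal}
Let $B\supset K$ be a definite quaternion algebra split at $\ell$. Let $F:B^\times\backslash B^\times(\bA_f)/\bA_f^\times\to\overline\FF_p$ be a non-zero smooth function which has, at almost all primes, the reduced Hecke eigenvalues of $f$ or of $g$. Suppose that $\sT^c$ acts on $F$ by a character $\chi_0^{-1}$. If $\chi:[\sT]\to\overline\FF_p^\times$ extends $\chi_0$ and has sufficiently large conductor at $\ell$, then
\[\int_{[\sT]/\sT^c}F(t\gamma)\chi(t)\,dt\ne0\qquad\text{for some }\gamma\in B_\ell^\times.\]
\end{proposition}
\begin{proof}
Write $[\sT]/\ker\chi_0=\Delta\times\ZZ_\ell$ with $\Delta$ finite. Let $\FF$ be a finite field containing the values of $F$ and the roots of unity of order dividing $\ell|\Delta|$, and let $\ell^e\,\|\,|\FF^\times|$. Suppose that $\chi|_{\ZZ_\ell}$ has order $\ell^n$ with $n>e$, and that all the integrals vanish. They then vanish for the conjugates of $\chi$ over $\FF$. These conjugates are the characters that agree with $\chi$ on $\Delta\times\ell^{n-e}\ZZ_\ell$. Hence
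\begin{equation}\label{eq:trace}
\int_{\Delta\times\ell^{n-e}\ZZ_\ell}F(t_0t\gamma)\chi(t)\,dt=0\qquad\text{for all }t_0,\gamma .
\end{equation}

Identify $B_\ell$ with $M_2(\QQ_\ell)$ so that $\sqrt{-r}$ is antidiagonal. For a suitable constant $n_0$, put $\gamma_n=\diag(\ell^{n+n_0},1)$. As $n$ grows, conjugation by $\gamma_n$ carries $\ell^{n-e}\ZZ_\ell$ arbitrarily close to the group of upper unipotent matrices $\mathbf n(s)$ with $s\in\ell^{-e}\ZZ_\ell$. It carries $\chi$ to one of finitely many non-trivial characters $\psi$ of that group. For $\gamma'\in B_\ell^\times$ put
\[F'(x)=\int_{\ell^{-e}\ZZ_\ell}F(x\mathbf n(s)\gamma')\psi(s)\,ds.\]
The function $F$ is not $\SL_2(\QQ_\ell)$-invariant. Otherwise it would factor through $\Nm$, by strong approximation, and would be Eisenstein. So the Fourier support of the span of its translates, with respect to the $\mathbf n(s)$, is not $\{0\}$. This support is stable under dilations, hence is all of $\QQ_\ell$. For each $\psi$ we may therefore fix $\gamma'$ with $F'\neq0$.

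Let $\delta_1,\dots,\delta_d$ represent $\Delta/\sT^c$. For large $n$, equation \eqref{eq:trace} with $\gamma=\gamma_n\gamma'$ reads
\begin{equation}\label{eq:rel}
\sum_i\chi(\delta_i)F'(t_0\delta_i\gamma_n)=0\qquad\text{for all }t_0 .
\end{equation}
The group $\sT(\bA_f^\ell)/\sT^c$ is torsion-free and injects into $[\sT]/\sT^c$. So the $\ell$-components of the $\delta_i$ are distinct modulo $\sT(\QQ)$. Under this condition, the theorem of Cornut--Vatsal \cite[Corollary 2.10]{CV} says the following. Given a compact open subgroup $U'$, for all large $n$ and all $b_1,\dots,b_d\in B^1(\bA_f)$, there is $t_0$ with $t_0\delta_i\gamma_n\in B^\times b_i\delta_i\gamma_nU'$ for every $i$.

Varying $b_1$ alone in \eqref{eq:rel}, we see that $F'$ is constant on $B^1(\bA_f)\delta_1\gamma_n$. It vanishes there because $\psi\ne1$. The same applies after translating all the $\delta_i$ by any element of a fixed finite subset of $\sT(\bA_f)$. So $F'$ vanishes on one of the two sets where $\epsilon_K\circ\Nm$ is constant, $\epsilon_K$ being the quadratic character of $K$. By Lemma~\ref{lem:res}(i), there are infinitely many primes $v$ inert in $K$ at which the eigenvalue of $F'$ is non-zero. The operator $T_v$ exchanges the two sets. Thus $F'=0$, a contradiction.
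\end{proof}

Embed $\cO_K$ in $M_2(\ZZ)$, with fixed point $\tau_K$ in the upper half-plane. Let $E/\cW$ be the corresponding CM elliptic curve and $\Omega$ the period of a N\'eron differential, divided by $2\pi i$. Let $\delta$ be the Maass--Shimura operator lifting $q\,d/dq$. As $p$ is unramified in $K$, the action of $\cO_K$ splits the Hodge filtration of $E$ over $\cW$. For an integral form $h$ of weight $w$, the values $\Omega^{-w-2j}(\delta^jh)(\tau_K,\gamma)$ with $\gamma\in\GL_2(\bA_f^p)$ therefore lie in $\cW$.

We attach a scalar function $F_\varphi$ to an integral vector $\varphi$ in two situations.
\begin{enumerate}
\item[(a)] $\varphi$ lies in the representation $\pi$ generated by $f^{D'}$ or by $g^D$, and $F_\varphi$ is a fixed coordinate of $\varphi$ in a basis of weight vectors for $K^\times$.
\item[(b)] $\varphi$ lies in the representation $\pi$ of $\GL_2$ generated by $g$, and $F_\varphi(\gamma)=\Omega^{2-k_f}(\delta^b\varphi)(\tau_K,\gamma)$.
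\end{enumerate}
In each case there is a unique infinity type for which the integral of $F_\varphi$ against a Hecke character of $\sT$ makes sense.

\begin{corollary}\label{cor:toric}
For $v\in S\setminus\{\ell\}$, fix a character $\chi_v$ of $\sT(\QQ_v)$ that is trivial if $\pi_v$ is one-dimensional and non-trivial if $\pi_v$ is a twist of the Steinberg representation. Let $\chi$ be a Hecke character of $\sT$, unramified outside $S$, with these components and the required infinity type. If its conductor at $\ell$ is large, then $\int_{[\sT]}F_\varphi\,\chi\doteq1$ for some $\cW$-linear combination $\varphi$ of $S$-adic translates of the newvector. If $\pi$ comes from $g$ and $\chi_{q_f}=1$, no translation at $q_f$ is needed.
\end{corollary}
\begin{proof}
We first show that $F_\varphi\bmod\varpi$ is a function on a definite quaternion algebra $B$, and that it is non-zero for the newvector. In case (a) it is a function of level $1+p\cO_{B,p}$ at $p$, where $B=D'$ or $D$. It is non-zero because $\cV_j/\varpi$ is irreducible under $\GL_2(\FF_p)$ for $j<p$.

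In case (b) we argue as in \cite{Ser}. The reduction $\overline E$ is supersingular, since $p$ is inert in $K$. Take $B=\mathrm{End}(\overline E)\otimes\QQ$. The group $1+p\cO_{B,p}$ acts trivially on $H^1_{\rm dR}(\overline E)$, so we again get a function of that level. The group $\cO_{B,p}^\times$ moves the splitting of the Hodge filtration through $p^2$ positions. The value of $\delta^bg$ is a polynomial of degree $b$ in the splitting, whose leading coefficient is $\pm k_g(k_g+1)\cdots(k_g+b-1)$ times the value of $g$. If our function vanished, $g\bmod\varpi$ would vanish at every supersingular point. It would then be divisible by the Hasse invariant, which is impossible since $k_g<p-1$.

For $v\in S$ the reduction of $\pi_v$ is irreducible, so $\varphi\mapsto F_\varphi$ is injective modulo $\varpi$. The group $\sT(\QQ_v)$ is compact, has pro-order prime to $p$, and acts simply transitively on $\mathbb P^1(\QQ_v)$. A principal series therefore contains all its characters. An unramified twist of the Steinberg representation at an inert prime contains all the non-trivial ones. So we may choose $\varphi\not\equiv0$ on which each $\sT(\QQ_v)$ acts by $\chi_v^{-1}$. If $\pi$ comes from $g$, the spherical vector at $q_f$ is fixed by $\sT(\QQ_{q_f})$. Now apply Proposition~\ref{prop:vatsal} to the reduction of the $p$-adic avatar of $\chi$.
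\end{proof}

\subsection{Triple products with two CM forms}
Let $\psi_1,\psi_2$ be unitary Hecke characters of $K$ whose theta lifts $\sigma_1,\sigma_2$ to $\GL_2$ have weights $a+2$ and $b+2$. Put
\[\chi=\psi_1\psi_2,\qquad\chi'=(\psi_1\psi_2^c)^{-1}.\]
A sequence of such pairs is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item The $\psi_i$ are unramified outside $S_0$, and $\chi,\chi'$ are trivial on $\bA^\times$.
\item The characters $\chi,\chi'$ are non-trivial at every $v\mid N_f/q_f$.
\item Their conductors are bounded away from $\ell$ and tend to infinity at $\ell$.
\end{itemize}

\begin{proposition}\label{prop:A}
For all but finitely many terms of an admissible sequence, there are integral $h_i\in\sigma_i$ with $\lambda_f(h_1h_2)\doteq1$.
\end{proposition}
\begin{proof}
Write $D'=K\oplus Kj$ with $j$ a unit at $p$, and put $P(z_1+z_2j)=z_1^{a+1}z_2^{b+1}$. Up to a unit, $P$ is a matrix coefficient of $\cV_{k_f-2}$ between two weight vectors. The characters $\chi$ and $\chi'$ are unramified at the inert prime $q_f$, hence trivial there. By \eqref{eq:ES} and Corollary~\ref{cor:toric}, applied twice, there is $\Phi$ such that
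\[I(h)=\iint_{[\sT]^2}\theta_1'(t_1,t_2,h;\Phi,P)\,\chi(t_1)\chi'(t_2)\,dt_1dt_2\qquad\text{satisfies}\qquad\lambda_f(I)\doteq1 .\]

The pair $(t_1,t_2)$ acts on $K$ and $Kj$ through $s_1=t_1/t_2$ and $s_2=t_1/\bar t_2$, and $\chi(t_1)\chi'(t_2)=\psi_1(s_1)\psi_2(s_2)$. So $I$ is the integral, over the torus $\Nm s_1=\Nm s_2$, of the part $u_1=u_2$ of a product of two binary theta kernels.

Let $U'\subset\widehat\cO_K^\times$ be an open subgroup, maximal outside $S$, which fixes $\Phi$ in the variable $z_2$ and lies in $\ker\psi_2$. Consider
\[\widetilde\Phi(z_1,u_1;z_2,u_2)=\Phi(z_1+z_2j,u_1)\,\mathbf 1_{\Nm U'}(u_2/u_1).\]
This is a sum of integral pure tensors. Integrating its theta kernel against $\psi_1(s_1)\psi_2(s_2)$ over all $(s_1,s_2)$ therefore gives a sum of products $h_1h_2$ of integral forms in $\sigma_1$ and $\sigma_2$. In this integral only terms with $u_2\Nm s_2/u_1\Nm s_1\in\Nm U'$ contribute. For these, $u_2/u_1$ is a local norm everywhere, hence a norm from $K$. Unfolding the sum over $u_2/u_1$ against $s_2\in K^\times$ shows that the integral is $\doteq I$. So $\lambda_f(h_1h_2)\doteq1$ for one of the products.
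\end{proof}

\begin{proposition}\label{prop:B}
There is an admissible sequence for each term of which the $\sigma_i$ transfer to $D^\times$ and there are integral $h_i^D\in\sigma_i^D$ with $\lambda_g(h_1^D*h_2^D)\doteq1$.
\end{proposition}
\begin{proof}
\emph{Step 1: two toric periods.} Identify $D\otimes\CC$ with $M_2(\CC)$ so that $K$ is diagonal. Let $w_0\in\cV_{a-b}$ be the weight vector that corresponds to polynomials in the first row. Choose Hecke characters $\chi_1,\chi_2$ of $\sT$, unramified outside $S$, as follows.
\begin{itemize}
\item Their infinity types are those for case (b) and for the $w_0$-coordinate of $g^D$, respectively.
\item Both are trivial at $q_f$ and $r$, and $\chi_2$ is trivial at $q_g$.
\item Their other components at $v\mid N$ are fixed characters, non-trivial on the norm-one group $K_v^1$.
\item Their conductors at $\ell$ are large and different.
\end{itemize}
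Such characters exist. The only compatibility condition comes from $\sqrt{-r}\in\sT(\QQ)$, and it can be met at $\ell$. By \eqref{eq:ES} and Corollary~\ref{cor:toric}, there is $\Phi$, standard at $q_f$, with
\begin{equation}\label{eq:unit}
\Omega^{2-k_f}\iint_{[\sT]^2}\lambda_g\bigl(\delta^b\theta_1(t_2,\cdot,(\tau_K,t_1);\Phi),w_0\bigr)\,\chi_1(t_1)\chi_2(t_2)\,dt_1dt_2\doteq1 .
\end{equation}

\emph{Step 2: passage to isometry groups.} Let $\mathsf H$ be the torus $\{\Nm t_1=\Nm t_2\}/\mathbb G_m$. The map $(t_1,t_2)\mapsto(t_1/t_2,t_1/\bar t_2)$ identifies it with $K^1\times K^1$, and $\mathsf H\to\sT^2$ is an isogeny of degree $2$. Write $\nu_1\otimes\nu_2$ for the restriction of $\chi_1\otimes\chi_2$ to $\mathsf H$. Up to order and inversion, $\nu_1\nu_2$ and $\nu_1/\nu_2$ are the restrictions of $\chi_1$ and $\chi_2$ to $K^1$.

Since the class number is odd, $\bA_{K,f}^\times=K^\times K^1(\bA_f)\widehat\cO_K^\times$. So $[\sT]^2$ is a union of translates of the image of $[\mathsf H]$ by unit ideles. After translating $\Phi$ at $S_0$, we may integrate over $[\mathsf H]$ in \eqref{eq:unit}. Next unfold the sum over $u$ in \eqref{eq:theta} against $\cO_D[1/S]^\times$. This writes $\lambda_g$ as a finite sum of integrals over cosets of $D^1$, and one of them must be a unit. We obtain an $S_0$-adic translate $g_0$ of $g^D$ and an integral Schwartz function $\phi$ on $D_{S_0}$ with
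\begin{equation}\label{eq:unit2}
\int_{[D^1]}\int_{[\mathsf H]}\bigl(g_0(y),\vartheta(y,t;\phi)\bigr)\,(\nu_1\otimes\nu_2)(t)\,dt\,dy\doteq1 .
\end{equation}
Here $\vartheta$ is the term $u=1$ of the kernel in \eqref{eq:unit}, including the factor $\Omega^{2-k_f}$. It is a theta function for the Weil representation $\omega$ of the symplectic space $D\otimes\QQ^2$.

\emph{Step 3: factorization.} The algebra $K\otimes K=K\times K$ acts on $D\otimes\QQ^2$ and splits it into two orthogonal summands. Both are stable under right multiplication by $D^1$, and the two factors of $\mathsf H$ act on them by scalars. Hence $\omega=\omega_1\otimes\omega_2$, and the theta distribution is a product $\vartheta_1\otimes\vartheta_2$. The metaplectic covers split over the unitary groups of the summands. The group $D^1$ has no non-trivial automorphic character, and a character of $\mathsf H$ can be absorbed into the splittings. So we may assume that the factorization is equivariant for $D^1\times\mathsf H$. We now describe it locally.

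At a prime $v\ne q_g$, take the partial Fourier transform in one column of $D_v=M_2(\QQ_v)$. In the new model, $D^1(\QQ_v)$ acts by the Weil representation of the quadratic space $M_2(\QQ_v)$, and $\mathsf H$ acts by left and right multiplication. The two summands come from a decomposition $M_2(\QQ_v)=K_v\oplus K_vj$. Thus $\omega_{i,v}$ is the usual Weil representation of $\SL_2\times\mathrm{SO}(2)$. If $v\notin S_0$, then $M_2(\ZZ_v)$ is the orthogonal sum of two self-dual lattices. The standard vector is then a product of two spherical vectors.

At $S_0$, the intertwining operators between Schr\"odinger models are invertible over $\cW$. The integral Schwartz functions thus form a tensor product of two stable lattices.

At infinity we use the Fock model attached to $\tau_K$. It is the ring of polynomials on $M_2(\CC)$. For $P$ harmonic, the polynomial $\Nm^jP$ corresponds to $\delta^j$ of the theta series of $P$, evaluated at $\tau_K$. The factorization separates the variables into the two eigenspaces of left multiplication by $K$, that is, into the two rows. The polynomials that occur in $\vartheta$ are $\Nm^b$ times those of degree $a-b$ in the first row. They form the summand $\cV_{a-b}$ of the space $\cV_a\otimes\cV_b$ of polynomials of bidegree $(a,b)$. We regard $\vartheta_1$ and $\vartheta_2$ as taking values in $\cV_a$ and $\cV_b$. Then $\vartheta$ is a finite sum of products $\vartheta_1*\vartheta_2$.

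Every integral polynomial of degree $a+b$ is a sum of terms $\Nm^jP$ with $P$ harmonic and integral. The integrality of CM values then shows that the product of any value of $\vartheta_1$ and any value of $\vartheta_2$ on integral data lies in $\cW$. Rescaling the two factors by inverse constants, we may assume that both are integral. Put
\[h_i^1(y)=\int_{[K^1]}\vartheta_i(y,s)\nu_i(s)\,ds.\]
By \eqref{eq:unit2}, for one of the products in the sum we have
\begin{equation}\label{eq:unit3}
\int_{[D^1]}(g_0,h_1^1*h_2^1)\doteq1 .
\end{equation}
The $h_i^1$ are integral forms on $D^1$, spherical outside $S_0$. They have the Hecke eigenvalues of the binary theta series attached to the $\nu_i$.

\emph{Step 4: return to $D^\times$.} Extend $h_i^1$ by zero to a form on $D^\times$ of small level at $S_0$. By \cite[Theorem 4.1.2]{Ram}, the automorphic representations in which it has a non-zero component are twists of a single one, $\sigma_i^D$. This comes from a Hecke character $\psi_i$ with $\psi_i|_{K^1}=\nu_i^{\pm1}$. The $\psi_i$ and the twisting Dirichlet characters are unramified outside $S_0$, so the latter have order prime to $p$.

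Since $\chi_1$ and $\chi_2$ have different conductors at $\ell$, the character $\nu_i^2$ is non-trivial modulo $\varpi$. Hence $\psi_i^c/\psi_i$ does not factor through the norm modulo $\varpi$, and non-isomorphic twists have incongruent Hecke eigenvalues. The components of the extension of $h_i^1$ are therefore integral. Twisting each of them back, we find an integral form in $\sigma_i^D$ whose restriction to $D^1$ is $h_i^1$.

Finally, apply Fourier inversion to \eqref{eq:unit3} on the group of components, whose order is prime to $p$. After one more twist of $\sigma_1^D$, the integral over $[D^\times]$ is a unit. Moving the translation from $g_0$ to the other two forms gives $\lambda_g(h_1^D*h_2^D)\doteq1$.

This non-vanishing forces $\psi_1\psi_2$ to be trivial on $\bA^\times$. On $K^1$, the characters $\chi,\chi'$ agree with $\chi_1,\chi_2$ up to order and inversion. The image of $K_v^1$ has finite index in $\sT(\QQ_v)$. Letting the conductors of $\chi_1$ and $\chi_2$ at $\ell$ grow thus gives an admissible sequence.
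\end{proof}

\subsection{The endoscopic lattice}
Let $A$ be the module of integral $W$-valued forms on $G$ of level $U$, localized at $\rb_f\oplus\rb_g(m)$. Let $\cE\subset A$ be its intersection with the sum of the $\Pi(f',g')$ over all congruent pairs.

\begin{theorem}\label{thm:prim}
There is a $U$-invariant $\Phi$ for which $\Theta_\Phi:M^\vee\to\cE$ is an isomorphism.
\end{theorem}
\begin{proof}
Choose $(\psi_1,\psi_2)$ satisfying both Propositions~\ref{prop:A} and~\ref{prop:B}. By Lemmas~\ref{lem:link} and~\ref{lem:prod}, the form $(h_1^D*h_2^D)\otimes h_1h_2$ is congruent to an element of $\cU$. The functional $\lambda_{f,g}$ takes a unit value on it. Hence $\Theta_\Phi(\lambda_{f,g})\not\equiv0\bmod\varpi$ for some $\Phi$.

By Lemma~\ref{lem:hecke}, the forms $\Theta_\Phi(\lambda_{f,g})$ lie in $\Pi(f,g)$. Their reductions span a non-zero $G(\QQ_S)$-stable space. By Lemma~\ref{lem:irr}, this space is the whole reduction of the lattice of integral forms in $\Pi(f,g)$. It therefore contains a non-zero $U$-fixed vector. After averaging, we may take $\Phi$ to be $U$-invariant.

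By Lemma~\ref{lem:hecke} again, $\Theta_\Phi$ maps $M^\vee$ into $\cE$, and its kernel modulo $\varpi$ is an $\cH_f\otimes\cH_g$-submodule. This kernel does not contain the socle, so it is zero. The rank of $\cE$ is at most the number of congruent pairs, which is the rank of $M^\vee$. The theorem follows.
\end{proof}

\section{Congruences and results}\label{sec:res}
\subsection{The inner product}
Fix $\Phi$ as in Theorem~\ref{thm:prim} and put $F=\Theta_\Phi(\lambda_{f,g})$.

\begin{proposition}\label{prop:inner}
We have $\langle\cE,F\rangle\subset\La\cW$.
\end{proposition}
\begin{proof}
The form $F$ is an eigenform and $\Theta_\Phi(\lambda_0)$ generates $\cE$ as a Hecke module. So it suffices to treat $\Theta_\Phi(\lambda_0)$. We may assume that $\Phi$ is invariant under the level groups of $M_f$ and $M_g$. Let $Z(x)$ be the first Fourier coefficient of $\langle\theta_2(x,\cdot,\cdot\,;\Phi),g_1\rangle$. The difference $Z-\Theta_\Phi(\lambda_0)$ involves only eigenforms on $\GL_2$ that are not congruent to $f$. It is therefore orthogonal to $F$.

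We unfold $\langle Z,F\rangle$. The group $G(\ZZ[1/S])$ acts transitively on the pairs $(\xi,u)$ with $\xi\in\cO_D[1/S]^2$, $u$ an $S$-unit and $uQ(\xi)=1$. Indeed, by Eichler's theorems, $\xi^\perp$ is free on a vector of norm $Q(\xi)$. The stabilizer of $((1,0),1)$ is $\diag(1,\cO_D[1/S]^1)$. Hence $\langle Z,F\rangle$ is a $\cW$-linear combination of periods
\[\int_{[D^1]}\bigl(F(\diag(1,x_2)x),w\bigr)\,dx_2,\]
with $x\in G(\QQ_S)$ and with $w\in W$ fixed by $\diag(1,D^1)$. Absorb $x$ into $\Phi$. Such a period then equals $\lambda_f(\Xi)$, where
\[\Xi(h)=\int_{[D^1]}\lambda_g\bigl(\theta_2(\diag(1,x_2),\cdot,h;\Phi),w\bigr)\,dx_2 .\]

The polynomials attached to $w$ have the form $\sum_{i+j=b}P_i(\xi_1)\,\Nm(\xi_1)^i\,\Nm(\xi_2)^j$, with $P_i$ harmonic and integral of degree $k_g-2$. By the Siegel--Weil formula, integration over $x_2$ replaces the sum over $\xi_2$ by an Eisenstein series of weight $2$, times a volume lying in $\cW$. This gives
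\[\Xi=\sum_{i+j=b}\sum_\kappa\delta^ig_{i,\kappa}\cdot\delta^jE_\kappa .\]
Here $\kappa$ runs over $\GL_2(\ZZ_S)$ modulo the Borel subgroup and a small principal congruence subgroup. The series $E_\kappa$ has weight $2$, trivial characters and section the characteristic function of the coset of $\kappa$. The form $g_{i,\kappa}$ is an integral multiple of a translate of the theta lift of $g^D$ for $P_i$ and the function $(\xi_1,u)\mapsto(\kappa\Phi)(\xi_1,0,u)$. It is thus an integral vector in the representation generated by $g$.

The image of $\delta$ is orthogonal to $f$. So $\lambda_f(\Xi)$ is a sum of terms $\pm\lambda_f(g_{i,\kappa}\,\delta^bE_\kappa)$, which are Rankin--Selberg integrals \cite{Jac}. The archimedean factor is
\[(b+1)!\,(-4\pi)^{-b}\int_0^\infty e^{-4\pi y}y^{k_f-b-2}\,dy\doteq\pi^{1-k_f}.\]
Since $k_f-b-1=s_0+1$, the primes outside $S$ contribute $L^S(f\times g,s_0+1)/\zeta^S(2)$, and $\zeta^S(2)\doteq\pi^2$. The integral at $S$ is the value of a Laurent series in variables $v^{-s_v}$, $v\in S$. Its coefficients lie in $\cW$, because the Whittaker functions and the section are integral. After division by the local $L$-factors it becomes a Laurent polynomial, still with coefficients in $\cW$. Each term therefore lies in $\La\cW$.
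\end{proof}

Let $\cH$ be the algebra generated by the $T_v^G$ acting on $A/\cE$.

\begin{theorem}\label{thm:cong}
Suppose that $\varpi\mid\La$. There is a homomorphism $\cH\to\cW/\La$ with $T_v^G\mapsto a_v(f)+v^ma_v(g)$. For every $\Pi$ that contributes to $A/\cE$, the representation $\rho_\Pi$ is irreducible and unramified outside $Np$.
\end{theorem}
\begin{proof}
The pairing on $A$ is perfect and $F\not\equiv0\bmod\varpi$. So $\langle\cdot,F\rangle:A\to\cW/\La$ is surjective. It is Hecke equivariant, and it kills $\cE$ by Proposition~\ref{prop:inner}. This gives the homomorphism. The level $U$ is hyperspecial outside $N$. If $\rho_\Pi$ were reducible, Lemma~\ref{lem:res}(iii) would give $\Pi=\Pi(f',g')$ for a congruent pair, and $\Pi$ would contribute only to $\cE$.
\end{proof}

\subsection{The Bloch--Kato Selmer group}\label{sub:BK}
\begin{theorem}\label{thm:lower}
We have $\Fitt_\cO(\fX)\subset\La\cO$.
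\end{theorem}
\begin{proof}
We may assume that $\varpi\mid\La$. Enlarge $\cO$ so that the finitely many $\rho_\Pi$ of Theorem~\ref{thm:cong} are defined over it, and let $\cH$ now be the $\cO$-algebra generated by the $T^G_v$. It is reduced and has an ideal $J$ with $\cH/J=\cO/\La$. Modulo $J$, the trace of $\bigoplus\rho_\Pi$ is that of $\rho_f\oplus\rho_g(m)$.

By \cite[Theorem 1.4.4, Proposition 1.5.1]{BC}, the image of $\cH[G_\QQ]$ under $\bigoplus\rho_\Pi$ has the form
\[\begin{pmatrix}M_2(\cH)&M_2(\mathfrak b)\\ M_2(\mathfrak c)&M_2(\cH)\end{pmatrix},\qquad\mathfrak{bc}\subset J,\]
with $\mathfrak b,\mathfrak c\subset\cH[1/p]$ finitely generated. Its diagonal blocks modulo $J$ are $\rho_f$ and $\rho_g(m)$. The module $\mathfrak b$ is faithful because each $\rho_\Pi$ is irreducible. Hence $\Fitt_\cH(\mathfrak b)=0$, and so $\Fitt_\cO(\mathfrak b/J\mathfrak b)\subset\La\cO$.

The column $X=\mathfrak b^2\oplus\cH^2$ is a stable lattice in $\bigoplus\rho_\Pi$, and there is an exact sequence
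\[0\to\rho_f\otimes\mathfrak b/J\mathfrak b\to X/JX\to\rho_g(m)/\La\to0 .\]
Pushing out gives a map
\[\Hom(\mathfrak b/J\mathfrak b,\cO/\La)\to H^1(\QQ,T/\La)\subset H^1(\QQ,T\otimes\QQ_p/\ZZ_p),\]
which is injective by \cite[Theorem 1.5.5]{BC}. The resulting classes are unramified outside $Np$. They are trivial at $v\mid N$ by Lemma~\ref{lem:res}(ii).

Each extension is a quotient of $X\oplus\rho_f$. At $p$ it is thus a Fontaine--Laffaille module with weights in $[0,p-2]$. In that category, $\mathrm{Ext}^1$ is the cokernel of a map between modules of homomorphisms. So the extension lifts to a crystalline extension of $\rho_g(m)$ by $\rho_f$ (see \cite[\S2]{DFG}), and it satisfies the Bloch--Kato condition. We conclude that $\fX$ surjects onto $\mathfrak b/J\mathfrak b$.
\end{proof}

\subsection{Iwasawa theory}
Assume {\bf(Ord)}. Let $F^\circ\TT\supset F^+\TT$ be the rank-three summand given by $F^+\rho_\f\otimes\rho_\g+\rho_\f\otimes F^+\rho_\g$. On the residual graded pieces, inertia at $p$ acts by the following powers of the cyclotomic character:
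\[s_0+1,\ m+1\ \text{ on }F^+;\qquad 1-m\ \text{ on }F^\circ/F^+;\qquad 1-s_0\ \text{ on }\TT/F^\circ .\]
If $m=1$, Frobenius acts on the residual $F^\circ/F^+$ by $a_p(f)/a_p(g)\neq1$. Hence, residually,
\begin{equation}\label{eq:local}
H^0(\QQ_p,\TT/F^\circ)=H^0(\QQ_p,F^\circ/F^+)=0,\qquad H^2(\QQ_p,F^+)=H^2(\QQ_p,F^\circ/F^+)=0 .
\end{equation}
Fix an integer $c>1$ prime to $6Np$ with $c^2\not\equiv1\bmod p$. Let $\Delta_n$ be the $p$-part of $(\ZZ/n)^\times$.

\begin{theorem}[Kings--Loeffler--Zerbes]\label{thm:KLZ}
For square-free $n$ prime to $6cNp$, there are classes $\BF_n\in H^1(\QQ,\TT[\Delta_n])$, unramified outside $Npn$, with the following properties.
\begin{enumerate}
\item[i)] The image of $\BF_n$ in $H^1(\QQ_p,(\TT/F^\circ)[\Delta_n])$ is zero.
\item[ii)] The corestriction of $\BF_{nv}$ is $e_v\BF_n$, where $e_v$ is congruent modulo $v-1$ to a unit multiple of $\det(1-\Fr_v\mid\TT[\Delta_n])$.
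\item[iii)] There is an $R$-linear map $\mathrm{Col}:H^1(\QQ_p,F^\circ\TT/F^+\TT)\to R$ with $\mathrm{Col}(\BF_1)=H_\f L_p(\f,\g)$.
\end{enumerate}
\end{theorem}
See \cite[Definition 8.1.1, Proposition 8.1.7]{KLZ} for (i), \cite[Theorem 3.4.1]{LLZ} for (ii), and \cite[Theorems 8.2.8 and 10.2.2, Proposition 10.1.1]{KLZ} for (iii). The reciprocity law contains the factor $c^2-c^{2s+2-k_f-k_g}$. This equals $c^2-1$ at $(f,g,s_0)$, so it is a unit of $R$, and we have divided by it.

\begin{theorem}\label{thm:IMC}
The three assertions of Theorem~\ref{intro:B} hold.
\end{theorem}
\begin{proof}
Let $C_+$ and $C_\circ$ be the Selmer complexes of $\TT$ for $F^+$ and $F^\circ$. By Lemma~\ref{lem:res}(ii), the primes dividing $N$ play no role. By \eqref{eq:local}, the complex $\mathbf R\Gamma(\QQ_p,F^\circ\TT/F^+\TT)$ is isomorphic to $R[-1]$. So there is an exact triangle
\[C_+\to C_\circ\xrightarrow{\ \mathrm{loc}\ }R[-1].\]

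Lemma~\ref{lem:res}, \eqref{eq:local} and Theorem~\ref{thm:KLZ} show that Theorem~\ref{thm:ES} applies to $(\TT,F^\circ\TT)$. Thus $C_\circ=[R^{h+1}\xrightarrow{d}R^h]$, and $\BF_1$ is a multiple of the vector $z$ of signed maximal minors of $d$. The complex $C_+$ is given by the square matrix obtained by adding the row $\mathrm{loc}$ to $d$. Its determinant $\mathcal D=\pm\mathrm{loc}(z)$ generates $\Fitt_R\widetilde H^2_{\rm f}(\QQ,\TT)$. By Theorem~\ref{thm:KLZ}(iii),
\begin{equation}\label{eq:div}
H_\f L_p(\f,\g)=\mathfrak u\,\mathcal D\qquad\text{for some }\mathfrak u\in R.
\end{equation}

Let $x_0:R\to\cO$ be the specialization at $(f,g,s_0)$, which carries $\TT$ to $T(1)$. By base change, $x_0(\mathcal D)$ generates the Fitting ideal of $\widetilde H^2_{\rm f}(\QQ,T(1))$. By duality \cite{Nek}, this group is dual to $\widetilde H^1_{\rm f}(\QQ,T\otimes\QQ_p/\ZZ_p)$. Local duality turns \eqref{eq:local} into
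\[H^0(\QQ_p,\overline T/F^+\overline T)=0,\qquad H^2(\QQ_p,F^+\overline T)=0.\]
The first equality shows that $\widetilde H^1_{\rm f}$ is the Selmer group with local condition $H^1(\QQ_p,F^+T\otimes\QQ_p/\ZZ_p)$. The second shows that this condition is divisible. It is therefore the image of $H^1(\QQ_p,F^+T\otimes\QQ_p)=H^1_{\rm f}(\QQ_p,T\otimes\QQ_p)$. So $x_0(\mathcal D)$ generates $\Fitt_\cO(\fX)$.

The interpolation formula \cite[Theorem 2.7.4]{KLZ} and the complex functional equation give, up to units of $\cO$,
\[x_0\bigl(H_\f L_p(\f,\g)\bigr)=\eta_f\frac{L(f\times g,s_0)}{\pi^{k_f-1}\langle f,f\rangle}=\La .\]
Here the gamma factors are units because $p>k_f$. The Euler factors at $p$ are congruent to $1$, except for a single one when $m=1$, which is a unit by {\bf(Ord)}.

By Theorem~\ref{thm:lower}, $x_0(\mathcal D)\in\La\cO$. Since $\La\ne0$, equation \eqref{eq:div} shows that $x_0(\mathfrak u)$ is a unit. As $R$ is local, $\mathfrak u$ is a unit. This proves (i) and (iii). Specialization at $(f,g)$ gives a square presentation of $\widetilde H^2_{\rm f}(\QQ,\TT^{\rm cyc})$ whose determinant is $\eta_fL_p(f,g)\ne0$, up to a unit. This proves (ii).
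\end{proof}

\subsection{An example}
Let $f=q+204q^2-6561q^3+\cdots$ be the rational newform of weight $18$ and level $3$. Let $g=\eta(z)^8\eta(2z)^8$, of weight $8$ and level $2$. Put $E=(3E_2(3z)-E_2(z))/2$. The trace to $\Gamma_0(3)$ of the Rankin--Cohen bracket $\frac15[g,E(2z)]_4$ is
\[264q+25632q^2+2246400q^3-10062816q^4+121978512q^5-879989184q^6+\cdots.\]
Its component along $f$ is $2^2\cdot3^2\cdot137/61$. The prime $137$ does not divide $\eta_f$, so Rankin's formula gives $\mathrm{ord}_{137}\La=1$. The hypotheses {\bf(Irr)} and {\bf(Gen)} for $p=137$ follow from $a_2(f)=204$, $a_3(g)=12$, and the eigenvalue $a_2=-528$ of the cusp form of weight $18$ and level one. By Theorem~\ref{thm:lower}, the Bloch--Kato Selmer group of $\Hom(\rho_g(5),\rho_f)$ has an element of order $137$.

\appendix
\section{Locally restricted Euler systems without a rank-one element}\label{app}
The choice of auxiliary primes by means of Bockstein maps and commutators is due to OpenAI, Fan--Wan and Xu; see \cite[\S\S1.5, 1.7]{Xu}. We give a version that works over any coefficient ring and allows a local condition at $p$.

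\subsection{Set up}
Let $R$ be a complete Noetherian local ring with maximal ideal $\m$ and finite residue field $\mathbf k$ of odd characteristic $p$. Let $\Sigma\ni p$ be a finite set of primes. Let $X$ be a finite free $R$-module with a continuous action of $G_{\QQ,\Sigma}$, and let $F\subset X$ be a $G_{\QQ_p}$-stable direct summand. We assume the following.
\begin{enumerate}
\item[{\bf(H1)}] The rank of $F$ is one more than the rank of the fixed part of complex conjugation. We have $H^0(\QQ_p,\overline X/\overline F)=H^2(\QQ_p,\overline F)=0$, and $H^*(\QQ_v,\overline X)=0$ for $v\in\Sigma\setminus\{p\}$.
\item[{\bf(H2)}] The representation $\overline X$ is absolutely irreducible and not isomorphic to $\overline X^*(1)$. Some $\sigma_0\in G_\QQ$ that fixes all solvable extensions of $\QQ$ acts on $\overline X$ by $-1$.
\end{enumerate}
Let $C$ be the Selmer complex of $(X,F)$. By duality and the Euler characteristic formula, $C\otimes^{\mathbf L}\mathbf k$ has cohomology only in degrees $1$ and $2$, of dimensions $h+1$ and $h$. The first group is the Selmer group $\mathcal S$ of $\overline X$. The second is dual to the dual Selmer group $\mathcal S^*\subset H^1(\QQ,\overline X^*(1))$. Thus $C=[R^{h+1}\xrightarrow{d}R^h]$ with $d\equiv0\bmod\m$. Let $z\in\ker d$ be the vector of signed maximal minors of $d$.

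\begin{theorem}\label{thm:ES}
Let $c_n\in H^1(\QQ,X[\Delta_n])$ be classes unramified outside $\Sigma$ and $n$, defined for all square-free $n$ prime to a fixed integer. If they satisfy (i) and (ii) of Theorem~\ref{thm:KLZ} for $(X,F)$, then $c_1\in Rz$.
\end{theorem}

\subsection{Euler system bounds}
Fix $\nu\ge1$. Call a prime $v\notin\Sigma$ \emph{auxiliary} if $v\equiv1\bmod p^\nu$, every prime of $\Sigma$ is a $p$-th power modulo $v$, and $\Fr_v=-1$ on $\overline X$. The local cohomology at such a prime vanishes. Allowing ramification at $v$ thus does not change $C$, and $e_v$ is a unit.

Let $\chi_v:G_\QQ\to\ZZ/p$ be a character of conductor $v$. It is trivial on the decomposition groups at $\Sigma$. Cup product with $\chi_v$ defines a bilinear form $\beta_v$ on $\mathcal S\times\mathcal S^*$.

\begin{lemma}\label{lem:span}
As $v$ runs over the auxiliary primes outside any finite set, the $\beta_v$ span the space of bilinear forms on $\mathcal S\times\mathcal S^*$.
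\end{lemma}
\begin{proof}
Let $t=\sum x_i\otimes y_i\ne0$, with the $x_i\in\mathcal S$ linearly independent and the $y_i\in\mathcal S^*$ linearly independent. We must find $v$ with $\beta_v(t)\ne0$. Choose representing cocycles. The class of $\sum x_i\cup y_i$ in $H^2(G_{\QQ,\Sigma},\mathbf k(1))$ is locally trivial, hence zero. Write $\sum x_i\cup y_i=\partial\epsilon$.

At an auxiliary prime $v$ we have $x_i=\partial\xi_i$ with $\xi_i=-\frac12x_i(\Fr_v)$. Compute the Poitou--Tate pairing with the global cochain $\chi_v\cup\epsilon$. The places in $\Sigma$ contribute nothing, and we get
\[\beta_v(t)=\pm\mathrm{inv}_v\Bigl(\chi_v\cup\bigl(\epsilon-\textstyle\sum\xi_i\cup y_i\bigr)\Bigr).\]
The cocycle $\epsilon-\sum\xi_i\cup y_i$ is unramified at $v$, whereas $\chi_v$ is ramified. So $\beta_v(t)\ne0$ exactly when this cocycle is non-zero on $\Fr_v$.

Let $L=\QQ(\overline X,\mu_{p^\nu})$. The element $\sigma_0$ is central in $\mathrm{Gal}(L/\QQ)$ and acts by $-1$ on $\overline X$ and $\overline X^*(1)$. Hence restriction to $G_L$ is injective on $H^1$. By {\bf(H2)}, the values of $((x_i),(y_i))$ on $G_L$ then span $\bigoplus_i\overline X\oplus\bigoplus_i\overline X^*(1)$ over $\mathbf k$. For $\sigma,\tau\in G_L$ we have
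\[\epsilon([\sigma,\tau])=\pm\sum_i\bigl(\langle x_i(\sigma),y_i(\tau)\rangle-\langle x_i(\tau),y_i(\sigma)\rangle\bigr).\]
So some commutator $\zeta$ in $G_L$ has $\epsilon(\zeta)\ne0$. All the $x_i$ and $y_i$ vanish on $\zeta$, and $\zeta$ fixes the $p$-th roots of the primes in $\Sigma$.

Apply Chebotarev's theorem to $\sigma_0$ and to $\sigma_0\zeta$ in a large finite quotient of $G_\QQ$. Both choices give auxiliary primes. The two values on Frobenius differ by $\epsilon(\zeta)$, so one of them is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ES}]
We may assume that $h\ge1$. It suffices to show that $c_1\in Rz+\m^eR^{h+1}$ for every $e\ge1$. Put $R_0=R/\m^e$, and choose $\nu$ with $(1+t)^{p^\nu}-1\in(p^e,t^{2e+1})$. By Lemma~\ref{lem:span}, there are $s=h(h+1)$ auxiliary primes $v_i$ whose forms $\beta_{v_i}$ are a basis. Let $n$ be their product. Sending a generator of $\Delta_{v_i}$ to $1+t_i$ gives a map
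\[R[\Delta_n]\to R':=R_0[t_1,\dots,t_s]/(t_1,\dots,t_s)^{2e+1}.\]

The Selmer complex over $R'$ is represented by a matrix $d+Y$ with $Y\equiv0$ modulo the $t_i$. Modulo $\m$, the coefficient of $t_i$ in $Y$ is the Bockstein map, which is a non-zero multiple of $\beta_{v_i}$. So the $s$ entries of $Y$ form another system of variables, and $R'=R_0[Y]/(Y)^{2e+1}$.

Put $Z=d+Y$. This is a generic matrix over $R_0$, and $(Y)^{2e+1}\subset(Z)^{e+1}$ because $\m^e=0$ in $R_0$. The class $c_n$ gives a vector $c'\in R_0[Z]^{h+1}$ with $Zc'\equiv0\bmod(Z)^{e+1}$. By the norm relations, its value at $Z=d$ is a unit multiple of $c_1$.

The homogeneous components of $c'$ of degree less than $e$ are killed by $Z$. The Hilbert--Burch complex of a generic $h\times(h+1)$ matrix is exact over any base ring. So these components are multiples of the vector of signed maximal minors of $Z$. The remaining components vanish at $Z=d$. Hence $c_1$ is a multiple of $z$ modulo $\m^e$.
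\end{proof}

\end{document}
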